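\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}
\numberwithin{equation}{section}

\newcommand{\NA}{\mathfrak{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hC}{\widehat{\mathcal{C}}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\img}{\mathrm{Im}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
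\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fl}{\mathfrak{l}}

\title[Nichols algebras of large rank]{Nichols algebras of large rank over
semisimple Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite-dimensional Nichols algebras of connected tuples of at
least nine irreducible Yetter-Drinfeld modules over an arbitrary complex
semisimple Hopf algebra, up to equivalence of the associated braid group
representations. Besides braidings of diagonal type, the building blocks form
three explicit series. They come from parabolic subalgebras of the classical
quantum groups at an eighth or twelfth root of unity. The proof recovers a
tensor factorization of the root objects from the Weyl groupoid. As an
application we obtain new infinite series of finite-dimensional Nichols
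algebras over semisimple Hopf algebras.
\end{abstract}

\maketitle

\section*{Introduction}

The nilradical of a parabolic subalgebra of $\gl_m$ consists of block upper
triangular matrices. Let $N_1,\dots,N_n$ be the block sizes and $X_a$ the
vector representation of $\gl_{N_a}$. Then the nilradical is generated by the
irreducible modules
\[ X_1\ot X_2^*,\quad X_2\ot X_3^*,\quad\dots,\quad X_{n-1}\ot X_n^* \]
over the Levi subalgebra. For the quantum groups of \cite{Lu} the same modules
are braided by the $R$-matrix, and they generate a \emph{Nichols algebra}, the
quotient of their tensor algebra by the kernels of the quantum symmetrizers.
At $q=e^{\pi i/\ell}$ one can pass to the semisimplified category of tilting
modules, where $X_a$ has dimension $\sin(N_a\pi/\ell)/\sin(\pi/\ell)$. If
$\ell\in\{4,6\}$ and all $N_a$ have the same parity, then the generators have
integer dimensions. Together with their orthogonal and symplectic analogues we
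call such families \emph{parabolic tuples} (Def.~\ref{de:par}).

Now let $H$ be any semisimple Hopf algebra over $\CC$ and
$M=(M_1,\dots,M_\theta)$ a tuple of irreducible Yetter-Drinfeld modules over
$H$. To classify the finite-dimensional Hopf algebras with coradical $H$, one
first has to decide when
\[ \NA(M)=\NA(M_1\oplus\cdots\oplus M_\theta) \]
is finite-dimensional. Heckenberger and Schneider \cite{HS1}, building on
\cite{AHS}, attached a root system and a Weyl groupoid to $M$. Their theory
makes no use of the structure of $H$, but the classifications based on it do.
Diagonal braidings were classified in \cite{H}. Tuples of rank $\theta\ge2$
over non-abelian groups were classified by Heckenberger and Vendramin
\cite{HV1,HV2}, and pairs over groups with a $3$-cocycle by Li \cite{Li2}. For
recent progress in rank one over groups see \cite{AHV,AAHLRV}. For other
semisimple Hopf algebras, to our knowledge, only particular algebras and
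families have been treated; see for instance \cite{AGM}.

Our main result, Thm.~\ref{th:main}, solves the problem for all $H$ at once in
large rank. Call two objects \emph{t-equivalent} if the braid groups have the
same characters on their tensor powers. Such objects have Nichols algebras with
the same Hilbert series. We prove:
\begin{quote}
\emph{Let $M$ be connected and $\theta\ge9$. Then $\NA(M)$ is
finite-dimensional if and only if $M_1\oplus\cdots\oplus M_\theta$ is
t-equivalent to a sum of pairwise centralizing copies of one object, which is
either of diagonal type with finite-dimensional Nichols algebra, or the sum of
a parabolic tuple.}
\end{quote}
The theorem also holds for semisimple quasi-Hopf algebras, and in that
generality every parabolic tuple occurs. The bound $9$ is the point beyond
which there are no sporadic finite Weyl groupoids \cite{CH}. We do not classify
the tuples of smaller rank.

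The main step is carried out in Sect.~\ref{sec:dec}. Starting from the root
objects alone, we enlarge the category so that the root object of $e_a-e_b$
factors as $X_a\ot X_b^*$. This uses the extension theory of Etingof, Nikshych
and Ostrik \cite{ENO}. The irreducibility of the braided adjoint powers, proved
in \cite{HS1}, then says that the braiding of each $X_a$ satisfies the Hecke
relation, and integrality leaves few possibilities for the parameters. The plan
is modelled on the coordinatization of root-graded Lie algebras \cite{BM}.
Obtaining skein relations by rotating a crossing is familiar from the
reconstruction theorems of \cite{KW,TW}. The special role of $\ell=4,6$ is
known from braid representations with finite image, see \cite{R}. Parabolic
Nichols algebras were studied in \cite{CL}, and semisimplifications of Nichols
algebras occur in \cite{CrL,AAHLRV}.

In Sect.~\ref{sec:app} we realize several series of parabolic tuples over
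semisimple Hopf algebras; for the others we have only quasi-Hopf realizations.
In particular, for each $\theta\ge2$ we obtain Nichols algebras of type
$A_\theta$ and dimensions
\[ 8^{\binom{\theta+1}2},\qquad 72^{\binom{\theta+1}2},\qquad
 12^{jk}\,36^{\binom j2+\binom k2}\quad(j+k=\theta+1). \]
The factors $12$ and $72$ come with the Hilbert series of the Fomin-Kirillov
algebra on three generators and of the $72$-dimensional Nichols algebra of the
tetrahedron. Over groups these two algebras are confined to small rank. We also
show that only diagonal braidings occur in large rank if $\dim H$ is odd.

\section{Preliminaries}

We work over $\CC$ and refer to \cite{EGNO} for tensor categories. We write
$UV$ for $U\ot V$, and $U\subset V$ if $U$ is isomorphic to a subobject of $V$.
Unless stated otherwise, a category is a weakly integral braided fusion
category. It carries the spherical structure for which $d(U)$ is the
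Frobenius-Perron dimension. Tensor functors preserve the corresponding traces.
If $U$ is simple, then $d(U)^2\in\ZZ$, and the twist $t_U$ is a root of unity.
For simple $U,V$, the double braiding $c^2_{U,V}=c_{V,U}c_{U,V}$ acts on a
simple summand $S\subset UV$ by $t_S/(t_Ut_V)$.

The objects of integer dimension form a fusion subcategory. If these are all
objects, the category is \emph{integral}. The finite-dimensional
Yetter-Drinfeld modules over a semisimple Hopf or quasi-Hopf algebra form an
integral category. Conversely, an integral category embeds into its center,
which is the Yetter-Drinfeld category of a semisimple quasi-Hopf algebra, or
dually of a coquasi-Hopf algebra.

Two objects \emph{centralize} each other if their double braiding is the
identity. An object is \emph{transparent} if it centralizes all objects. We
call a category \emph{reduced} if every simple transparent object other than
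$\one$ is invertible with twist $-1$. The \emph{mirror} of an object is the
same object with the reversed braiding.

Recall de-equivariantization from \cite[Sect.\,4]{DGNO}. If
$\mathrm{Rep}\,\Gamma\subset\cC$ is a Tannakian subcategory of transparent
objects, there is a braided tensor functor $\cC\to\cC_\Gamma$ sending its
objects to multiples of $\one$. The group $\Gamma$ acts on $\cC_\Gamma$ by
braided autoequivalences, and the image of a simple object is a multiple of the
sum of an orbit of simple objects. If $\cC$ is integral, so is $\cC_\Gamma$. If
$\mathrm{Rep}\,\Gamma$ is maximal, then $\cC_\Gamma$ is reduced.

The component $\NA^k(V)$ of the Nichols algebra is the image in $V^{\ot k}$ of
the quantum symmetrizer $S_k$, an element of the group algebra of the braid
group $\mathbb{B}_k$. The Hilbert series is $\sum_kd(\NA^k(V))x^k$. For a tuple
$M=(M_1,\dots,M_\theta)$ of simple objects let $V(M)=\oplus_iM_i$ and
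$\NA(M)=\NA(V(M))$. Join $i\ne j$ if $M_i$ does not centralize $M_j$. The tuple
is \emph{connected} if this graph is.

By \cite[Thm.\,1.1]{HS2}, $(\ad V)^k(W)$ is isomorphic to
$Z_k\subset V^{\ot k}W$, where $Z_0=W$, $Z_k=\varphi_k(VZ_{k-1})$, and
\begin{equation}\label{eq:phi}
 \varphi_1=1-c^2_{V,W},\qquad
 \varphi_k=1-c^2_{V,V^{\ot k-1}W}+(1\ot\varphi_{k-1})c_{12}.
\end{equation}
This rests on identities between braids, so it holds in all our categories.

\begin{defin}
Objects $V,V'$ of two categories are \emph{t-equivalent} if every
$\beta\in\mathbb{B}_k$, $k\ge1$, has the same trace on $V^{\ot k}$ and on
$V'^{\ot k}$.
\end{defin}

\begin{lemma}\label{le:teq}
The Nichols algebras of t-equivalent objects have the same Hilbert series.
\end{lemma}

\begin{proof}
By a theorem of Godfard \cite[Thm.\,1.1]{Go}, the pure braid group
representations of any braided fusion category are semisimple. Hence
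$\mathbb{B}_k$ acts semisimply on $\Hom(S,V^{\ot k})$ for each simple $S$. For
an irreducible representation $\rho$ put
$m_\rho=\sum_Sd(S)[\Hom(S,V^{\ot k}):\rho]$. The trace on $V^{\ot k}$ is
$\sum_\rho m_\rho\,\mathrm{tr}\,\rho$, so it determines the $m_\rho$. Finally,
$d(\NA^k(V))=\sum_\rho m_\rho\,\mathrm{rank}\,\rho(S_k)$.
\end{proof}

For Yetter-Drinfeld modules over semisimple Hopf algebras, the proof shows that
t-equivalence means isomorphism of the braid group representations. This is the
notion introduced in \cite{AG}.

\section{Weyl groupoids and root objects}

We need two results from the literature.

\begin{theor}\label{th:roots}
Let $M$ be a tuple of simple objects in an integral category such that $\NA(M)$
is finite-dimensional. Then $M$ admits all reflections, and its Weyl groupoid
has a finite root system $\Delta\subset\ZZ^\theta$. There are simple
\emph{root objects} $M_\al$, $\al\in\Delta$, with $M_{\al_i}=M_i$ and
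$M_{-\al}\simeq M_\al^*$, such that the following hold.
\begin{enumerate}
\item $\NA(M)\simeq\ot_{\al\in\Delta_+}\NA(M_\al)$ as graded objects.
\item The tuples obtained from $M$ by reflections are the tuples
$(M_\beta)_{\beta\in B}$, where $B$ is a base of $\Delta$. Each of them
generates the same fusion subcategory.
\item Let $\al,\beta$ be a base of $\Delta\cap(\mathbb{R}\al+\mathbb{R}\beta)$,
and $k\ge0$. Then $(\ad M_\al)^k(M_\beta)$ is isomorphic to $M_{\beta+k\al}$ if
$\beta+k\al\in\Delta$, and is zero otherwise.
\end{enumerate}
\end{theor}

For Hopf algebras this is \cite[Lemma\,6.8, Thms.\,7.2, 7.3]{HS1}. For
coquasi-Hopf algebras, the finiteness of $\Delta$ and the decomposition (1),
for $M$ and all its reflections, are \cite[Thms.\,A--C]{Li1}. The reflection
theorem is proved in \cite{LL}, see \cite[Thm.\,2.27]{Li1}: if
$\NA(M)\simeq K_i\ot\NA(M_i)$, where $K_i$ is the algebra of coinvariants, then
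the Nichols algebra of the $i$-th reflection is $K_i\ot\NA(M_i^*)$. The rest
follows as in \cite{HS1}. The factors in (1) are unique, by induction on the
degree. So a reflection replaces $M_i$ by $M_i^*$ and only regrades the other
factors, which gives (2). For $\al=\al_i$, $\beta=\al_j$, both sides of (3) are
the component of $K_i$ of degree $\al_j+k\al_i$. In general, $\al$ and $\beta$
belong to the base of a chamber which lies in the sector $\al,\beta>0$ and
touches a generic point of $\al^\perp\cap\beta^\perp$.

\begin{theor}[{\cite[Thm.\,1.1]{CH}}]\label{th:CH}
A finite irreducible root system of a Weyl groupoid of rank $\theta\ge9$ is, in
suitable coordinates $e_1,\dots,e_n$, one of
\begin{itemize}
\item[(A)] $\{e_a-e_b\mid a\ne b\}$, where $n=\theta+1$,
\item[(B)] $\{\pm e_a\pm e_b\mid a\ne b\}\cup\{\pm e_a\mid 1\le a\le n\}$,
where $n=\theta$,
\item[(D)] $\{\pm e_a\pm e_b\mid a\ne b\}\cup\{\pm2e_a\mid a\in P\}$, where
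$n=\theta$ and $P\subset\{1,\dots,n\}$.
\end{itemize}
\end{theor}

Case (D) includes the usual types $C_n$ and $D_n$. After a signed permutation
of the coordinates, any given base has the form $\al_a=e_a-e_{a+1}$ for $a<n$,
together with $\al_n=e_n$ in case (B), and with $\al_n=2e_n$ (if $n\in P$) or
$\al_n=e_{n-1}+e_n$ (if $n\notin P$) in case (D).

\section{Hecke objects and parabolic tuples}

In this section $q$ is a root of unity, $\ell\ge2$ is the order of $q^2$, and
$z=q-q^{-1}$.

\begin{defin}
An object $X$ with scalar twist $t$ is a \emph{Hecke object} with parameters
$(z,t)$ if $T=c_{X,X}$ satisfies $T-T^{-1}=z$. An object $Y$ with scalar twist
is a \emph{BMW object} with parameters $(z,r)$ if it is self-dual via
$\ev:YY\to\one$ and $\coev:\one\to YY$, and if $s=c_{Y,Y}$ and
$e=\coev\circ\ev$ satisfy
\[ se=es=r^{-1}e,\qquad s-s^{-1}=z(1-e). \]
\end{defin}

Partial traces give $z\,d(X)=t-t^{-1}$. For a BMW object, $r=\pm t_Y$, and the
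number $\delta=\ev\circ\coev$ satisfies
\begin{equation}\label{eq:delta}
 \delta=(r/t_Y)\,d(Y)=1+(r-r^{-1})/z.
\end{equation}
Let $X$ be any simple object, with twist $t$, and let $e_X\in\End(XX^*)$ be
$d(X)$ times the projection onto $\one$. Rotation of the crossing shows that
$T-T^{-1}$ is a scalar if and only if $1-c^2_{X,X^*}$ factors through $\one$.
Since $c^2_{X,X^*}$ acts on $\one$ by $t^{-2}$, the Hecke relation is
equivalent to
\begin{equation}\label{eq:hecke}
 1-c^2_{X,X^*}=zt^{-1}e_X.
\end{equation}

\begin{lemma}\label{le:skein}
Consider pairwise centralizing Hecke and BMW objects. Let $V$ be a direct sum
of tensor products of these objects, their duals, and eigenspaces of the maps
$T$. Then the t-equivalence class of $V$ depends only on these expressions and
on the parameters.
\end{lemma}

\begin{proof}
The trace of a braid is a sum over the colorings of the components of its
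closure by the summands of $V$. Since the given objects centralize each other,
each term is a product of link invariants, one for each object. The
eigenprojections of $T$ are linear combinations of $1$ and $T$. So the
invariants of a Hecke object are determined by the HOMFLY skein relation. For a
BMW object, the trace of a braid on $k$ strands is $(\mathrm{sgn}\,\delta)^k$
times its closure by $\ev$ and $\coev$, which is determined by the Kauffman
skein relation.
\end{proof}

\begin{lemma}\label{le:ad}
Let $X$ be a simple Hecke object, and let $X,U,U'$ centralize each other. Put
$V=XU$, $W=U'X^*$ and $s=c_{U,U}$. Then
\[ (\ad V)(W)\simeq UU',\qquad
 (\ad V)^2(W)\simeq XU'\ot\img(1+zs-s^2). \]
If $U$ is invertible, $s^2=-1$ and $(\ad V)^2(W)\ne0=(\ad V)^3(W)$, then $s=z$.
\end{lemma}

\begin{proof}
We use \eqref{eq:phi} and reorder centralizing factors freely. By
\eqref{eq:hecke}, $\varphi_1=zt^{-1}e_X$, so $Z_1\simeq UU'$ is embedded by
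$\coev_X$. On $VZ_1$ the double braiding is $s^2$. Further, $c_{12}=T\ot s$,
and
\[ (1\ot e_X)(T\ot1)(1\ot\coev_X)=t\,(1\ot\coev_X). \]
Thus $\varphi_2=1-s^2+zs$ on $VZ_1$. In the last case this is the nonzero
scalar $p=2+zs$, so $Z_2=VZ_1$. On $VZ_2$ we get
\[ \varphi_3=1-s^4T^2+psT=(ps-z)T=2(s-z)T. \qedhere \]
\end{proof}

\begin{lemma}\label{le:X}
Let $X$ be a simple Hecke object with parameters $(z,t)$, and $d=d(X)$.
\begin{enumerate}
\item If $\ell\notin\{4,6\}$, then $X$ is invertible.
\item If $\ell\in\{4,6\}$ and $q=e^{\pi i/\ell}$, then $t=q^N$ with
$1\le N<\ell$. The corresponding values of $d^2$ are $1,2,1$ for $\ell=4$, and
$1,3,4,3,1$ for $\ell=6$.
\item The simple summands of $XX$ are the nonzero eigenspaces of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $d^2\in\ZZ$, we have $d^2|\sigma(z)|^2=|\sigma(t-t^{-1})|^2\le4$ for all
Galois automorphisms $\sigma$. If $\ell\notin\{4,6\}$, then some primitive
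$\ell$-th root of unity has negative real part, so $|\sigma(z)|^2>2$ for some
$\sigma$. This proves (1). For $\ell=4$ and $6$ we have $|z|^2=2$ and $1$.
Solving $t-t^{-1}=dz$ gives (2), except for the possibility $\ell=6$, $d^2=2$,
$t=(\pm1+i)/\sqrt2$. In that case the $q$-eigenspace of $T$ would have dimension
$(td+q^{-1}d^2)/(q+q^{-1})=1\pm1/\sqrt3$, which is not an algebraic integer.

(3) The summands of $XX^*$ have integer dimensions with sum $d^2\le4$. By
\eqref{eq:hecke}, those different from $\one$ have twist $t^2\ne1$. Suppose
that $XX^*$ has length at least three. Then it contains an invertible
$S\ne\one$, and a simple $S'\not\simeq\one,S^*$. Since $SX\simeq X$, also $SS'$
is a summand different from $\one$. The double braiding of $S$ with $X$ is a
scalar, so $S$ centralizes $S'$. Hence $t^2=t_{SS'}=t^4$, a contradiction. Thus
$\dim\End(XX)=\dim\End(XX^*)\le2$. If $T$ is a scalar, then $t=dT$, and $X$ is
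invertible. Otherwise $1$ and $T$ span $\End(XX)$. In both cases (3) follows.
\end{proof}

\begin{lemma}\label{le:Y}
Let $Y$ be a nonzero BMW object with $\delta^2\in\ZZ$. Assume that
$\ell\in\{4,6\}$ or $\delta\in\ZZ$. Then $\delta\in\{1,2\}$, or $\ell=6$ and
$\delta\in\{-1,3\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:delta}, $|\sigma(z)|\,|\sigma(\delta)-1|\le2$ for all $\sigma$. If
$\ell\in\{4,6\}$, then $|\sigma(z)|\ge1$. An irrational $\delta$ would have a
conjugate $\le-\sqrt2$, so $\delta\in\ZZ\setminus\{0\}$ in all cases. If
$\ell\ne6$, then $|\sigma(z)|>1$ for some $\sigma$. The claim follows.
\end{proof}

Now let $\ell\in\{4,6\}$ and $q=e^{\pi i/\ell}$. For the classical Lie algebras
we normalize the invariant form by making the usual weights $\varepsilon_i$
orthonormal. For $1\le N<\ell$ let $X(N)$ be the vector representation in the
semisimplified category of tilting modules of $U_q(\gl_N)$. We trivialize the
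transparent object $\det^{2\ell}$ to obtain a fusion category. Then $X(N)$ is a
simple Hecke object with parameters $(z,q^N)$. For $\ell=6$ let $Y(1)=\one$,
and let $Y(-1)$ and $Y(3)$ be the vector representations for $\fsp_2$ and
$\so_4$ in the corresponding categories. These are simple BMW objects with
$(\delta,r)=(1,1)$, $(-1,-i)$ and $(3,i)$.

\begin{defin}\label{de:par}
Let $\ell\in\{4,6\}$ and $n\ge3$, and let $N_1,\dots,N_n\in\{1,\dots,\ell-1\}$
have the same parity. Place the objects $X_a=X(N_a)$ and $Y(\delta)$ in
different factors of a Deligne product. The following tuples and their mirrors
are called \emph{parabolic}.
\begin{itemize}
\item[(A)] The tuple $(X_1X_2^*,\dots,X_{n-1}X_n^*)$.
\item[(B)] For $\ell=6$ and odd $N_a$, the tuple (A) followed by
$X_nY(\delta)$, where $\delta\in\{1,-1,3\}$.
\item[(D)] The tuple (A) followed by $X_{n-1}X_n$ if $N_n=1$, and by the
$(-q^{-1})$-eigenspace $\Lambda^2X_n$ of $c_{X_n,X_n}$ if $N_n>1$.
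\end{itemize}
\end{defin}

\begin{propo}\label{pr:par}
A parabolic tuple $M$ is a connected tuple of simple objects of an integral
category, and $\NA(M)$ is finite-dimensional.
\end{propo}

\begin{proof}
The entries are simple and have integer dimensions by Lemma~\ref{le:X}. The
tuple is connected by Lemma~\ref{le:ad}, and because the double braiding acts
on $X_n\subset X_n^*\ot\Lambda^2X_n$ by $q^{2-2N_n}\ne1$.

Let $m=\sum_aN_a$. Let $\mathfrak{g}$ be $\gl_m$ in case (A), $\so_{2m}$ in
case (D), and $\so_{2m+1}$, $\fsp_{2m+2}$, $\so_{2m+4}$ in case (B) with
$\delta=1,-1,3$. Let $\fl$ be the Levi subalgebra which is the product of the
$\gl_{N_a}$ and, in the last two cases, of $\fsp_2$ or $\so_4$. The entries of
$M$ are the images of the minuscule $U_q(\fl)$-modules $M_j^\natural$ whose
lowest weights are the simple roots $\gamma_j$ of $\mathfrak{g}$ outside $\fl$.

Let $W$ be the braided vector space of diagonal type with basis $(x_i)$ and
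matrix $(q^{(\gamma_i,\gamma_j)})$, indexed by all simple roots. Let
$W_\fl\subset W$ correspond to the simple roots of $\fl$. Since $W$ is of
finite Cartan type and the $q^{(\gamma_i,\gamma_i)}$ are roots of unity
different from $1$, the algebra $\NA(W)$ is finite-dimensional. By
\cite[Sect.\,13.2]{HS3}, its coinvariants over $\NA(W_\fl)$ form the Nichols
algebra of $\oplus_j(\ad\NA(W_\fl))(x_j)$, and the summands are irreducible
Yetter-Drinfeld modules over the bosonization of $\NA(W_\fl)$. So the $j$-th
summand is the simple module of lowest weight $\gamma_j$ over the small quantum
group of $\fl$. As $\gamma_j$ is minuscule, this is the restriction of
$M_j^\natural$. The squares of the root vectors act on it by zero, so the same
$R$-matrix gives both braidings.

Therefore $S_k$ vanishes on $(\oplus_jM_j^\natural)^{\ot k}$ for large $k$.
Semisimplification is a linear braided functor, so $S_k$ vanishes on
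$V(M)^{\ot k}$ as well. Passing to the mirror multiplies $S_k$ by an invertible
element.
\end{proof}

\section{Decompositions of root objects into tensor products}\label{sec:dec}

In this section $\cC$ is a reduced integral category generated by a connected
tuple $M$ of rank $\theta\ge9$ with $\dim\NA(M)<\infty$. We choose coordinates
as described after Thm.~\ref{th:CH}. Put $I=\{1,\dots,n\}$,
$M_{ab}=M_{e_a-e_b}$ and $E_{ab}=M_{ab}M_{ab}^*$. Let $\supp\al\subset I$ be
the set of coordinates occurring in a root $\al$. We call the roots
$\pm e_a\pm e_b$ \emph{long}. Inspection of the rank two subsystems and
Thm.~\ref{th:roots}(3) give the following.
\begin{itemize}
\item[(R1)] If $\al$ is long and $\supp\al\cap\supp\beta=\emptyset$, then
$M_\al$ centralizes $M_\beta$.
\item[(R2)] If $\al$, $\beta$ and $\al+\beta$ are long roots, then
$\img(1-c^2_{M_\al,M_\beta})\simeq M_{\al+\beta}$ and
$(\ad M_\al)^2(M_\beta)=0$.
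\end{itemize}
For $J\subset I$ let $\cC_J$ be the fusion subcategory of objects which
centralize all $M_{ab}$ with $a,b\notin J$. By (R1), $M_\al\in\cC_{\supp\al}$.
We write $\cC_{12}$ for $\cC_{\{1,2\}}$, and so on. The \emph{$\cC_J$-part} of
an object is its largest subobject in $\cC_J$.

\begin{lemma}\label{le:CJ}
(1) If $J\cup K\ne I$, then $\cC_J\cap\cC_K=\cC_{J\cap K}$.

(2) If $\al$ is long, then the $\cC_\emptyset$-part of $M_\al M_\al^*$ is
$\one$.
\end{lemma}

\begin{proof}
(1) Choose $p\notin J\cup K$. An object of $\cC_J\cap\cC_K$ centralizes
$M_{ap}$ for all $a\notin J\cap K$, $a\neq p$. Since
$M_{ab}\subset M_{ap}M_{pb}$, it lies in $\cC_{J\cap K}$. The other inclusion
is clear.

(2) Let $S\subset M_\al M_\al^*$ be simple and in $\cC_\emptyset$. It
centralizes all $M_{ab}$, and by (R1) all $M_\beta$ with $\supp\beta$ disjoint
from $\supp\al$. These roots contain a base, obtained by listing $\supp\al$
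first among the coordinates. Hence $S$ is transparent. If $S\ne\one$, then $S$
is invertible with twist $-1$ and $SM_\al\simeq M_\al$. Comparing twists gives
a contradiction.
\end{proof}

All sets $J\cup K$ occurring below have fewer than nine elements, so (1) always
applies.

\begin{lemma}\label{le:AA}
There are connected separable algebras $A\in\cC_1$ and $A'\in\cC_2$, with
$A\subset E_{14}$ and $A'\subset E_{32}$, such that $E_{12}\simeq A\ot A'$ as
algebras.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:CJ}, $\End(M_{12}M_{34})\simeq\Hom(E_{12},E_{34})$ is
one-dimensional. So $M_{12}M_{34}$ is simple, and likewise $M_{14}M_{32}$. By
(R2), $M_{14}\subset M_{12}M_{23}M_{34}$. Since $M_{23}\simeq M_{32}^*$, it
follows that $M_{12}M_{34}\simeq M_{14}M_{32}$. Passing to internal
endomorphisms, we obtain an isomorphism of algebras
\begin{equation}\label{eq:EE}
 E_{12}\ot E_{34}\simeq E_{14}\ot E_{32}.
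\end{equation}
Let $A$ be the $\cC_1$-part of $E_{14}$ and $A'$ the $\cC_2$-part of $E_{32}$.
They are the internal endomorphism algebras of $M_{14}$ and $M_{32}$ for the
actions of $\cC_1$ and $\cC_2$ on $\cC$. Hence they are connected and
separable.

We compare the $\cC_{12}$-parts in \eqref{eq:EE}. Let $S\subset E_{12}$ and
$S'\subset E_{34}$ be simple. If $SS'$ has a summand in $\cC_{12}$, then
$S'\in\cC_{12}\cap\cC_{34}$, so $S'=\one$. Thus the left side gives $E_{12}$.
Now let $S\subset E_{14}$ and $S'\subset E_{32}$ be simple. If $SS'$ has a
summand in $\cC_{12}$, then $S\in\cC_{14}\cap\cC_{123}=\cC_1$ and
$S'\in\cC_{32}\cap\cC_{124}=\cC_2$. Thus the right side gives $A\ot A'$.
\end{proof}

The next step constructs objects whose internal endomorphism algebras are $A$
and $A'$. In general they have irrational dimensions and do not lie in $\cC$.

\begin{propo}\label{pr:ext}
There are a finite cyclic group $G=\langle g\rangle$, a $G$-graded category
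$\hC$, and a braided tensor functor $F$ from its trivial component to $\cC$,
with the following properties.
\begin{enumerate}
\item Every root object $M_\al$ has a \emph{lift}, that is, an object $W$ with
$F(W)\simeq M_\al$.
\item The characters $\chi$ of $G$ are invertible objects of $\hC$ with
$F(\chi)=\one$. The double braiding of $\chi$ with an object of degree $h$ is
$\chi(h)$. Two lifts of $M_\al$ differ by a factor $\chi$.
\item There are simple objects $X_1,X_2$ of degree $g$ such that $X_1X_2^*$
lifts $M_{12}$, $F(X_1X_1^*)\simeq A$ and $F(X_2X_2^*)\simeq A'$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\Mod(A)$ be the $\cC$-module category of right $A$-modules. By \cite{DN},
$\Mod(A)\boxtimes_\cC\Mod(A')\simeq\Mod(A\ot A')$, where $A\boxtimes A'$
corresponds to $A\ot A'$. The right side is $\cC$ by Lemma~\ref{le:AA}. So
$\Mod(A)$ is invertible with inverse $\Mod(A')$.

Choose a finite cyclic group $G$ and a homomorphism to the Picard group of
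$\cC$ which sends $g$ to $\Mod(A)$. By \cite[Thm.\,7.12, Sect.\,8]{ENO}, the
obstructions to a braided $G$-crossed extension $\tC=\oplus_h\tC_h$ of $\cC$
with these components lie in $H^3(G,\mathrm{Inv}\,\cC)$ and
$H^4(G,\CC^\times)$, where $\mathrm{Inv}\,\cC$ is the group of invertible
objects. The second group is zero. The first obstruction vanishes after
inflation to the cyclic group of order $|G|\,|\mathrm{Inv}\,\cC|$. So we may
assume that $\tC$ exists.

Let $X\in\tC_g$ and $U\in\tC_{g^{-1}}$ correspond to $A$ and $A'$. They are
simple, $XX^*\simeq A$, $UU^*\simeq A'$, and the internal endomorphism algebra
of $XU\in\cC$ is $A\ot A'$. The object $M_{12}$ has the same algebra, so it
differs from $XU$ by an invertible object of $\cC$. We absorb this object in
$U$.

The crossed braiding gives $\one\subset XX^*\simeq g(X^*)X$. Hence $g$ fixes
$X$ up to isomorphism. In the same way it fixes $U$, and thus $M_{12}$. On
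$\cC$, the element $g$ acts by the braided autoequivalence which compares the
two $\al$-inductions to $A$-bimodules \cite[Sect.\,5.4]{ENO}. So it fixes every
object that centralizes $A$. This applies to $M_2,\dots,M_\theta$, since
$A\in\cC_1$ and $A\subset E_{14}$. Being braided, $g$ then fixes all
reflections of $M$, hence all root objects.

Let $\hC$ be the $G$-equivariantization of $\tC$ and $F$ the forgetful functor.
Then $\hC$ is a braided fusion category of integer Frobenius-Perron dimension,
and $F$ is braided on the trivial component \cite[Sect.\,4.4]{DGNO}. Since
$H^2(G,\CC^\times)=0$, a simple object fixed by $g$ has an equivariant
structure, unique up to a character. This gives (1) and (2). For (3), choose
equivariant structures on $X$ and $U^*$.
\end{proof}

We may replace $G$ by a larger cyclic group, pulling back $\tC$ and the
equivariant structures. This does not change the braidings of objects already
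constructed. So, whenever needed, we assume that a given root of unity has the
form $\chi(g)$.

Call a homogeneous object $U\in\hC$ \emph{$J$-local} if $F(UU^*)\in\cC_J$, and
\emph{pure} if the $\cC_\emptyset$-part of $F(UU^*)$ is $\one$. The following
facts are immediate from Lemma~\ref{le:CJ}.
\begin{itemize}
\item Lifts of $M_\al$ are $\supp\al$-local. They are pure if $\al$ is long.
\item If $U$ is $J$-local and $U'$ is $K$-local, then $U^*$ is $J$-local, and
the subobjects of $UU'$ are $(J\cup K)$-local.
\item An object which is $J$-local and $K$-local is $(J\cap K)$-local.
\item Tensor factors of a pure object are pure. A pure $\emptyset$-local object
is invertible.
\end{itemize}

\begin{lemma}\label{le:pure}
(1) Let $U$ be simple, pure and $J$-local, and let $U'$ be simple and
$K$-local, where $J\cap K=\emptyset$. Then $UU'$ is simple.

(2) Let $Z$ be $J$-local, and let $p\ne p'$ be outside $J$. Let $X_p$ be pure
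and $\{p\}$-local, and let $X_{p'}$ be $\{p'\}$-local. If $W$ is simple,
$W\subset ZX_pX_p^*$, and $W\chi\subset ZX_{p'}X_{p'}^*$ for some $\chi$, then
$W\subset Z$.
\end{lemma}

\begin{proof}
(1) A common simple summand $S$ of $UU^*$ and $U'U'^*$ satisfies
$F(S)\in\cC_\emptyset$. By purity, $S=\one$. Hence $\End(UU')$ is
one-dimensional.

(2) Choose a simple $S\subset X_pX_p^*$ with $W\subset ZS$. Then
$S\subset Z^*W\subset Z^*ZX_{p'}X_{p'}^*\chi^{-1}$. So
$F(S)\in\cC_p\cap\cC_{J\cup\{p'\}}=\cC_\emptyset$, and $S=\one$.
\end{proof}

\begin{propo}\label{pr:X}
There are pairwise centralizing simple Hecke objects $X_a\in\hC$, $a\in I$,
with a common parameter $z\ne0$, such that $X_a$ is pure, $\{a\}$-local and of
degree $g$, and $X_aX_b^*$ lifts $M_{ab}$ for all $a\ne b$.
\end{propo}

\begin{proof}
We start with $X_1,X_2$ from Prop.~\ref{pr:ext}. Let $b\ge3$ and let $W$ be a
lift of $M_{2b}$. By (R2) there is a lift $W'\subset X_1X_2^*W$ of $M_{1b}$.
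Choose a simple $U\subset X_2^*W$ with $W'\subset X_1U$. Then $U$ is
$\{2,b\}$-local. It is also $\{1,b\}$-local, since $U\subset X_1^*W'$. So $U$
is $\{b\}$-local. By Lemma~\ref{le:pure}(1), $W\simeq X_2U$ and
$W'\simeq X_1U$. Put $X_b=U^*$, which is pure.

For distinct $a,b\ge3$ and $p=1,2$, (R2) gives a lift of $M_{ab}$ inside
$X_aX_p^*X_pX_b^*$. By Lemma~\ref{le:pure}(2), some lift is contained in
$X_aX_b^*$. This object is simple, so it is a lift.

Next we normalize the double braidings. For $a\ne b$ the object $X_aX_b$ is
simple, so $c^2_{X_a,X_b}$ is a root of unity $\kappa_{ab}=\kappa_{ba}$. By
(R1), $\kappa_{ac}\kappa_{bd}=\kappa_{ad}\kappa_{bc}$ for distinct $a,b,c,d$.
Choose $u_1$ with $u_1^2=\kappa_{12}\kappa_{13}/\kappa_{23}$, and put
$u_b=\kappa_{1b}/u_1$. Then $\kappa_{ab}=u_au_b$ for all $a\ne b$. After
tensoring $X_a$ with the character $g\mapsto u_a^{-1}$, the $X_a$ centralize
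each other.

Let $a,b,c$ be distinct, and $S=\img(1-c^2_{X_a^*,X_a})$. By (R2) for
$X_bX_a^*$ and $X_aX_c^*$, the object $X_bSX_c^*$ lifts $M_{bc}$. So it is
isomorphic to $X_bX_c^*\chi$ for some $\chi$. Hence $S$ is invertible and
$F(S)\in\cC_a\cap\cC_{bc}=\cC_\emptyset$. By purity, $S=\one$. Thus $X_a$
satisfies \eqref{eq:hecke} with some $z_a\ne0$.

Finally, $(\ad X_aX_b^*)^2(X_cX_a^*)=0$ by (R2). By Lemma~\ref{le:ad}, the
braiding $s$ of $X_b^*$ satisfies $s-s^{-1}=z_a$. Hence $z_a=z_b$.
\end{proof}

Write $T_a=c_{X_a,X_a}$. If $q$ is an eigenvalue of $T_1$, then $q$ is a root
of unity and $z=q-q^{-1}$. It remains to treat the roots outside the subsystem
of type (A).

\begin{propo}\label{pr:LY}
In cases \emph{(B)} and \emph{(D)} there is an invertible $L\in\hC$ with
$c_{L,L}=1$ which centralizes all $X_a$, such that $X_aX_bL$ lifts
$M_{e_a+e_b}$ for all $a\ne b$. In case \emph{(B)} there is a simple $Y$ which
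centralizes all $X_a$, such that $X_aY$ lifts $M_{e_a}$ for all $a$. In this
case one can take $L=\img(1+zs-s^2)$, where $s=c_{Y,Y}$, and then $L$
centralizes $Y$.
\end{propo}

\begin{proof}
Let $W$ be a lift of $M_{e_1+e_2}$. Applying (R2) twice, we find a lift
$W'\subset X_3X_1^*X_4X_2^*W$ of $M_{e_3+e_4}$. Choose a simple
$L\subset X_1^*X_2^*W$ with $W'\subset X_3X_4L$. It is $\{1,2\}$-local and
$\{3,4\}$-local, hence $\emptyset$-local. The objects $X_1X_2$ and $X_3X_4$ are
simple and pure. So $W\simeq X_1X_2L$ and $W'\simeq X_3X_4L$ by
Lemma~\ref{le:pure}(1). Thus $L$ is pure, and therefore invertible.

The double braiding of $L$ with $X_c$ is a scalar $\kappa_c$. For distinct
$c,c'\notin\{1,2\}$, the object $X_cX_{c'}^*$ centralizes $W$, $X_1$ and $X_2$,
so $\kappa_c=\kappa_{c'}$. Using $W'$, we get the same for
$c,c'\notin\{3,4\}$. So $\kappa_c$ is constant, and after tensoring $L$ with a
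character it is $1$. If $X_aX_bL$ lifts $M_{e_a+e_b}$, then $X_cX_bL$ lifts
$M_{e_c+e_b}$ for $c\ne a,b$, by Lemma~\ref{le:ad} and (R2). This gives the
lifts for all pairs.

In case (B) let $W$ be a lift of $M_{e_1}$. The roots $e_2-e_1$ and $e_1$ form
a base of a rank two subsystem, so there is a lift $W'\subset X_2X_1^*W$ of
$M_{e_2}$. As before we find a simple $\emptyset$-local $Y$ with $W\simeq X_1Y$
and $W'\simeq X_2Y$. Each $X_cY$ is simple, so its double braiding is a scalar.
By (R1) for $W$ and $W'$ this scalar is independent of $c$, and we normalize it
to $1$. By Lemma~\ref{le:ad} and Thm.~\ref{th:roots}(3), $X_aY$ lifts
$M_{e_a}$, and $X_aX_b\ot\img(1+zs-s^2)$ lifts $M_{e_a+e_b}$, for all $a\ne b$.
Comparing dimensions, we see that this image is invertible, and we take it as
our $L$. It centralizes $Y$, since $M_{e_1+e_2}$ centralizes $M_{e_3}$.

In both cases $\epsilon=c_{L,L}$ satisfies $\epsilon^2=1$, since $M_{e_1+e_2}$
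centralizes $M_{e_3+e_4}$. By (R2), $(\ad X_1X_2L)^2(X_3X_1^*)=0$. So
Lemma~\ref{le:ad} gives $\epsilon T_2-\epsilon T_2^{-1}=z$, and hence
$\epsilon=1$.
\end{proof}

In the fusion subcategory generated by the $X_a$, $L$ and $Y$, the object $L$
generates a Tannakian subcategory of transparent objects. De-equivariantization
sends $L$ to $\one$ and preserves all traces. We refer to this as
\emph{trivializing} $L$.

\begin{propo}\label{pr:end}
(1) If $\al_n=2e_n$, then $M_n$ has a lift $EL$, where $E$ is an eigenspace of
$T_n$.

(2) If $\al_n=e_{n-1}+e_n$, then $X_n$ is invertible.

(3) If $\al_n=e_n$, then $Y$ becomes a BMW object with parameter $z$ after
trivializing $L$.
\end{propo}

\begin{proof}
(1) Let $W$ be a lift of $M_{2e_n}$. For $p=1,2$ the roots $e_p-e_n$ and $2e_n$
form a base of a rank two subsystem. So $X_pX_nL\chi_p\subset X_pX_n^*W$ for
some character $\chi_p$. Equivalently,
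$W\chi_p^{-1}\subset X_nX_nLX_pX_p^*$. By Lemma~\ref{le:pure}(2),
$W\chi_1^{-1}\subset X_nX_nL$. Now apply Lemma~\ref{le:X}(3).

(2) Suppose that $S\subset X_n^*X_n$ is simple and $S\ne\one$. The double
braiding of $X_{n-1}X_n^*$ with $X_{n-1}X_nL$ acts on $X_{n-1}X_{n-1}SL$ by
$T_{n-1}^2$, by \eqref{eq:hecke}. Since $1-T_{n-1}^2=-zT_{n-1}$ is invertible,
$X_{n-1}X_{n-1}SL$ lies in the image of $1-c^2$. Hence this image is a lift of
$M_{2e_{n-1}}$. Both $M_{2e_{n-1}}$ and $F(X_{n-1}X_{n-1}L)$ lie in
$\cC_{n-1}$. So $F(S)\in\cC_{n-1}\cap\cC_n$, contrary to the purity of $X_n$.

(3) The object $L$ occurs once in $YY$, and $Y\simeq Y^*L$. After trivializing
$L$ we thus obtain $\ev$ and $\coev$ which make $Y$ self-dual, and
$e=\coev\circ\ev$ is a nonzero multiple of the projection onto that summand.
The braiding $s$ acts on it by a scalar $r^{-1}$. By Prop.~\ref{pr:LY},
\[ s-s^{-1}=z+ye\qquad\text{for some }y\in\CC. \]
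Rotation by means of $\ev$ and $\coev$ interchanges $s$ with $s^{-1}$, and $1$
with $e$. It gives $s^{-1}-s=ze+y$, and hence $(z+y)(1+e)=0$. If $e\ne-1$, then
$y=-z$, as required. If $e=-1$, then $Y$ is invertible. Rotating the scalar $s$
gives $s^{-1}=se=-s$. By Thm.~\ref{th:roots}(3),
$(\ad M_{e_n})^k(M_{1n})$ is nonzero for $k=2$ and zero for $k=3$. So $s=z$ by
Lemma~\ref{le:ad}, and $s-s^{-1}=2z=z(1-e)$.
\end{proof}

\section{Finite-dimensional Nichols algebras of large rank}

\begin{theor}\label{th:main}
Let $M$ be a connected tuple of $\theta\ge9$ simple objects in an integral
braided fusion category, for example of irreducible Yetter-Drinfeld modules
over a semisimple Hopf or quasi-Hopf algebra. Then the following are
equivalent.
\begin{enumerate}
\item $\NA(M)$ is finite-dimensional.
\item $V(M)$ is t-equivalent to a direct sum of pairwise centralizing copies of
an object $W$, where
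\begin{enumerate}
\item $W$ is a braided vector space of diagonal type, with roots of unity as
entries and with finite-dimensional Nichols algebra, as listed in \cite{H}, or
\item $W=V(M')$ for a parabolic tuple $M'$ of rank at least $\theta$.
\end{enumerate}
\end{enumerate}
\end{theor}

\begin{proof}
(2)$\Rightarrow$(1). The Nichols algebra of a sum of centralizing objects is
the tensor product of their Nichols algebras. So (1) follows from
Prop.~\ref{pr:par} and Lemma~\ref{le:teq}.

(1)$\Rightarrow$(2). We may assume that $M$ generates the category. Apply the
de-equivariantization by a maximal Tannakian subcategory
$\mathrm{Rep}\,\Gamma$ of transparent objects. Decompose the images of the
$M_i$ into simple objects, and the resulting tuple into connected components.
The group $\Gamma$ permutes the isomorphism classes of the summands of each
$M_i$ transitively. So, if $M_i$ does not centralize $M_j$, then every summand
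of $M_i$ fails to centralize some summand of $M_j$. It follows that each
component contains summands of all $M_i$, that isomorphic summands lie in the
same component, and that $\Gamma$ permutes the components transitively. The
components are therefore t-equivalent to each other. They have rank at least
$\theta$ and finite-dimensional Nichols algebras. Each generates a reduced
category, since it centralizes the others. Thus it suffices to treat one
component, and we may assume the setting of Sect.~\ref{sec:dec}.

By Props.~\ref{pr:X}--\ref{pr:end}, after lifting and trivializing $L$, the
tuple $M$ becomes a tuple $M''$ with entries $X_1X_2^*,\dots,X_{n-1}X_n^*$ and
at most one further entry. This entry is an eigenspace of $T_n$, or
$X_{n-1}X_n$ with $X_n$ invertible, or $X_nY$. All entries have integer
dimensions, and $V(M)$ is t-equivalent to $V(M'')$.

Consider the last case. If $\ell\notin\{4,6\}$, then $d(X_n)=1$ by
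Lemma~\ref{le:X}(1), so $\delta\in\ZZ$. Thus Lemma~\ref{le:Y} applies for all
$\ell$. In particular $d(Y)$, and hence every $d(X_a)$, is an integer. If
$\delta=2$, then $r\in\{q,-q^{-1}\}$ by \eqref{eq:delta}. Take an invertible
object $X_{n+1}$ with braiding $r$ in a new Deligne factor. It is a Hecke
object, and $X_{n+1}\oplus X_{n+1}^*$ is a BMW object with parameters $(z,r)$.
By Lemma~\ref{le:skein} we may replace $X_nY$ by the two entries
$X_nX_{n+1}^*$ and $X_nX_{n+1}$. This brings us to the second case, with $n+1$
in place of $n$. So in the last case we may assume that $\delta=1$, or that
$\ell=6$ and $\delta\in\{-1,3\}$.

If all entries of $M''$ are invertible, then the traces of braids depend only
on the scalars $c_{M''_i,M''_i}$ and $c^2_{M''_i,M''_j}$. So $V(M'')$ is
t-equivalent to a braided vector space of diagonal type, and (a) holds by
Lemma~\ref{le:teq}. By Lemma~\ref{le:X} this covers $\ell\notin\{4,6\}$, and
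also $\ell=4$ if $Y$ is present.

Now let $\ell\in\{4,6\}$, so that $z=\pm2i\sin(\pi/\ell)$. Tensoring all $X_a$
and $Y$ with the odd line of super vector spaces changes the sign of $z$ and
does not change $M''$. Hence we may assume $q=e^{\pi i/\ell}$. By
Lemma~\ref{le:X}(2), $X_a$ has twist $q^{N_a}$ with $1\le N_a<\ell$. The $N_a$
have the same parity, because $d(X_a)d(X_b)\in\ZZ$, and they are odd if $Y$ is
present. By \eqref{eq:delta}, $(\delta,r)$ is one of $(1,\pm1)$, $(-1,-i)$,
$(3,i)$.

Passing to the mirror and tensoring with the odd line again preserves $z$. It
replaces $T_a$ by $-T_a^{-1}$, $N_a$ by $\ell-N_a$, and $r$ by $-r^{-1}$. In
the three cases for the last entry we can therefore arrange that the eigenvalue
is $-q^{-1}$ (which forces $N_n>1$), that $N_n=1$, or that $r\ne-1$. Then $M''$
has the form and the parameters of a tuple in Def.~\ref{de:par}, and (b)
follows from Lemma~\ref{le:skein}.
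\end{proof}

\section{Applications for semisimple Hopf algebras}\label{sec:app}

By Prop.~\ref{pr:par}, every parabolic tuple occurs over a semisimple
quasi-Hopf algebra. We now realize several series over Hopf algebras.

\begin{theor}\label{th:Hopf}
Let $M'$ be a parabolic tuple such that all $N_a$ are even, or such that $M'$
is of type \emph{(A)} with $\ell=6$ and all $N_a=3$. Then there are a
semisimple Hopf algebra $H$ and a connected tuple $M$ of irreducible
Yetter-Drinfeld modules over $H$, given by the same expressions in Hecke
objects with the same parameters. In particular, $V(M)$ is t-equivalent to
$V(M')$, and $\NA(M)$ is finite-dimensional.
\end{theor}

\begin{proof}
Let $\cS$ be the semisimplified tilting category of $U_q(\fsl_2)$ in the first
case, and of $U_q(\fsl_3)$ in the second. Let $X\in\cS$ be the vector
representation. Hecke objects with $N=2$ and $N=3$ are obtained by tensoring
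$X$ with an invertible object with braiding $q^{1/2}$ and $q^{1/3}$,
respectively. For $\ell=6$ and $N=4$ take the mirror of $X$ and the braiding
$-q^{-1/2}$. The invertible objects can be chosen in categories of graded
vector spaces with trivial associator, braided by a bicharacter.

Form $M$ from these objects in the Deligne product, and let $\mathcal{D}$ be
the fusion subcategory generated by $M$. As a tensor category, the Deligne
product is $\cS^{\boxtimes n}\boxtimes\mathrm{Vec}_\Lambda$ for a finite
abelian group $\Lambda$. Since $\cS$ is braided, the tensor product is a tensor
functor $\cS^{\boxtimes n}\to\cS$. Forgetting the $\Lambda$-grading, we obtain
a tensor functor $\mathcal{D}\to\cS$. Its image lies in the trivial component
$\cS_0$ of the grading of $\cS$ by $\ZZ/2$ or $\ZZ/3$.

The component $\cS_1$ is a module category over $\cS_0$. For $\ell=4$ it has
one simple object. For $\ell=6$, the invertible objects of $\cS$ generate a
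Tannakian subcategory of $\cS_0$, and they permute the two or three simple
objects of $\cS_1$ simply transitively. The modules in $\cS_1$ over its regular
algebra form a module category over $\cS_0$ with one simple object. In all
cases $\cS_0$, and hence $\mathcal{D}$, has a fiber functor. So $\mathcal{D}$
is the category of comodules over a semisimple coquasitriangular Hopf algebra
$H$. It is a full braided subcategory of the Yetter-Drinfeld category of $H$.
The last claims follow from Lemmas~\ref{le:skein} and \ref{le:teq} and
Prop.~\ref{pr:par}.
\end{proof}

\begin{propo}\label{pr:Hilb}
Let $\ell\in\{4,6\}$, $1\le N\le N'<\ell$, and $K=\ell-N'$. The Nichols algebra
of $X(N)\boxtimes X(N')^*$, and that of its dual, have the Hilbert series
\[ h_{N,N'}(x)=\prod_{i=1}^N\prod_{j=1}^{K}\big(1+q^{N+K+2-2i-2j}x\big). \]
\end{propo}

\begin{proof}
By \cite{W}, $X(N)^{\ot k}=\oplus_\lambda V_\lambda\ot D^\lambda$. Here
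$\lambda$ runs over the partitions of $k$ with at most $N$ rows and
$\lambda_1-\lambda_N\le\ell-N$, and $D^\lambda$ is a simple self-dual module in
the block of $\lambda$ of the Hecke algebra. The same holds for $X(N')$ and for
the duals. The Hecke algebra is symmetric with dual bases $(T_w)$ and
$(T_{w^{-1}})$. On $D^\lambda\ot D^\mu\simeq\Hom_\CC(D^\mu,D^\lambda)$, the
symmetrizer $\sum_wT_w\ot T_w$ acts by $f\mapsto\sum_wT_wfT_{w^{-1}}$. By
Higman's criterion its image consists of the homomorphisms which factor through
a projective module. So it has rank one if $D^\lambda\simeq D^\mu$ is
projective, and is zero otherwise. The first case occurs exactly if
$\lambda=\mu$ is an $\ell$-core \cite{Ma}.

The numbers $\lambda_i+N-i$, $1\le i\le N$, differ by less than $\ell$. Hence
$\lambda$ is an $\ell$-core if and only if $\lambda_1\le\ell-N$. Applying this
to $N$ and $N'$, we see that the partitions in the $N\times K$ rectangle
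contribute, each with dimension $d(V_\lambda)d(V'_\lambda)$. Now
$d(V_\lambda)$ is the Schur polynomial
$s_\lambda(q^{N-1},q^{N-3},\dots,q^{1-N})$. The hook-content formula and the
identity $[N'+c]_q=[K-c]_q$ give
$d(V'_\lambda)=s_{\lambda'}(q^{K-1},q^{K-3},\dots,q^{1-K})$, where $\lambda'$
is the transposed partition. The dual Cauchy identity completes the proof.
\end{proof}

With $(k)_x=1+x+\cdots+x^{k-1}$ we get $h_{2,2}=(2)_x(4)_x$ for $\ell=4$. For
$\ell=6$,
\[ h_{2,4}=(2)_x^2(3)_x,\qquad h_{2,2}=h_{4,4}=(2)_x(3)_x(6)_x,\qquad
 h_{3,3}=(2)_x^2(3)_x(6)_x. \]

\begin{corol}\label{co:dim}
Let $\theta\ge2$ and $j+k=\theta+1$, where $j,k\ge0$. There are connected
tuples of $\theta$ irreducible Yetter-Drinfeld modules of dimension $2$, $4$
and $3$, respectively, over semisimple Hopf algebras, whose root systems are of
type $A_\theta$ and whose Nichols algebras have the dimensions
\[ 8^{\binom{\theta+1}2},\qquad 72^{\binom{\theta+1}2},\qquad
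 12^{jk}\,36^{\binom j2+\binom k2}. \]
\end{corol}

\begin{proof}
Apply Thm.~\ref{th:Hopf} in type (A). Take $\ell=4$ and all $N_a=2$; or
$\ell=6$ and all $N_a=3$; or $\ell=6$ with $j$ of the $N_a$ equal to $2$ and
$k$ equal to $4$. By Lemma~\ref{le:ad}, applied to the $X_a$ and to their
duals, the $a$-th reflection interchanges $X_a$ and $X_{a+1}$. So the root
system is of type $A_\theta$, and the root objects are the $X_aX_b^*$. Now use
Thm.~\ref{th:roots}(1) and Prop.~\ref{pr:Hilb}.
\end{proof}

\begin{remar}
The two series with $\ell=6$ are not t-equivalent to braidings of diagonal
type. Indeed, take a braid of writhe zero whose closure is the connected sum of
two equal trefoils. On a diagonal braiding $V$ its trace is $\dim V$. For
$\ell=6$ the normalized HOMFLY value of the trefoil is $t^{-2}-t^{-4}$, whose
square is $4$ for $N=3$ and $-3$ for $N=2,4$. So on our examples the trace is
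$16\dim V$ or $9\dim V$. For $\theta\ge4$ they also do not appear in the list
of \cite{HV2}, where in characteristic zero all irreducible summands have
dimension at most two.
\end{remar}

\begin{corol}
Let $H$ be a semisimple Hopf algebra of odd dimension, and let $M$ be a
connected tuple of at least nine irreducible Yetter-Drinfeld modules over $H$.
If $\NA(M)$ is finite-dimensional, then $V(M)$ is t-equivalent to a braided
vector space of diagonal type.
\end{corol}

\begin{proof}
The exponent of $H$ divides $(\dim H)^3$ \cite{EG}. So the twists of the simple
Yetter-Drinfeld modules have odd order, and the same is true in the category
$\cC$ from the proof of Thm.~\ref{th:main}. The double braiding of $M_{12}$ and
$M_{13}$ is $T_1^2$, and has an eigenvalue of order $\ell$. Hence $\ell$ is
odd, and that proof leads to case (a).
\end{proof}

\end{document}
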